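\documentclass[a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Asymptotic completeness for Schr\"odinger operators\\ with a random line or surface defect}
\author{Claude}
\date{Autonomous unpublished manuscript}

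\begin{document}
\maketitle

\begin{abstract}
A periodic line or surface defect can guide waves whose energies lie inside the spectrum of the surrounding medium. We prove that disorder destroys all such waves. For a continuum Schr\"odinger operator with an alloy-type potential along a subspace, the wave operators are almost surely complete on $[0,\infty)$. The spectrum there is purely absolutely continuous, and every state leaves the defect. This holds in every dimension and codimension and at every disorder strength, for bounded couplings with a density. We also prove completeness for the half-lattice with a random boundary potential, which Jak\v{s}i\'c and Last obtained in dimension two at large or small disorder. The proof replaces one cell of the defect by an effective source and follows the characteristic values of the source equation while the distant cells are switched off.
\end{abstract}

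\noindent\textbf{Mathematics Subject Classification (MSC2020).} 35P25, 47B80, 81U05.

\smallskip
\noindent\textbf{Keywords.} line defect, random surface potential, guided mode, effective source, asymptotic completeness, absolutely continuous spectrum.

\section{Introduction}

A potential concentrated near a line or a plane can carry waves along it. If it is periodic in the tangential directions, these waves may have energies inside the spectrum of the surrounding medium, since conservation of quasi-momentum keeps them from radiating. Disorder removes this conservation law, and one expects every guided wave to leak away. There are two things to prove. First, the disorder must not create localized states, or any other singular spectrum, at these energies. Second, there must be no \emph{surface states}, which travel along the defect forever and which absolute continuity alone does not exclude. Both follow if the wave operators are complete.

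For the discrete Laplacian on a half-lattice with a random boundary potential, Jak\v{s}i\'c and Last proved that the spectrum inside that of the free operator is almost surely purely absolutely continuous \cite{JL1}. In \cite{JL2} they excluded surface states in dimension two, when the disorder is either large or small enough. To our knowledge, intermediate disorder and higher dimensions have remained open. Less is known in the continuum. The wave operators exist \cite{HK}, the orthogonal complement of their range has been described dynamically \cite{DS,BM}, and localization holds near the bottom of the negative spectrum \cite{BS,KW}. We know of no result which excludes either singular spectrum or surface states at positive energies for the alloy-type model.

In this work we prove completeness for both models, in all dimensions and at all disorder strengths. The couplings are assumed to be bounded, independent and identically distributed, with a density. In the continuum the single-site potential is any bounded non-negative function of compact support. No covering condition is needed, and the translates may overlap.

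Our use of effective sources parallels the treatment of line defects by Ammari, Hiltunen and Yu \cite{AHY}, which builds on the fictitious source method of \cite{Wilcox}. There a modified inclusion is represented by sources placed in the unmodified medium. Guided modes then become characteristic values of an operator acting on a single cell, and these are followed by Gohberg--Sigal theory \cite{GS}. We make a similar reduction, but the unmodified medium is now the random one. The Floquet transform along the defect is no longer available, and stationarity takes its place.

The argument has two parts. In the first, we show that a stationary defect cannot convert an incoming free wave into a surface state. This is Pearson's proof of the Kato--Rosenblum theorem \cite{Pearson}, carried out per unit area of the defect; an abstract theorem of this kind is in \cite{LSSW}. Since the conclusion survives a change of one coupling, the sources which incoming waves induce in that cell cannot excite surface states either. In the second part, we show that these sources span all sources in the cell. On the lattice the cell is one-dimensional and a zero-one law suffices. In the continuum we switch off the distant cells along a complex path, keep the characteristic values from escaping to infinity, and apply Rellich's lemma at the end of the path. The notion of controllability and its eigenvector test are borrowed from control theory \cite{Hautus}. Averaging over one coupling to remove singular spectrum goes back to \cite{SW}.

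Section \ref{sec:prelim} collects the scattering theory that we need. In Section \ref{sec:source} we formulate the problem, introduce the effective sources and reduce completeness to two properties. Section \ref{sec:main} establishes these properties and the main result, Theorem \ref{thm:main}. In Section \ref{sec:ill} we discuss a disordered fibre and treat the lattice model. Section \ref{sec:concl} lists what is left open, and Appendix \ref{app:circles} contains an elementary estimate on circles.

\section{Preliminaries}\label{sec:prelim}

Throughout, $1\le k<d$, $x=(x',x'')\in\R^k\times\R^{d-k}$ and $H_0=-\Delta$ in $L^2=L^2(\R^d)$. Inner products are linear in the second argument. We write $\la x\ra=(1+|x|^2)^{1/2}$, and $1_A$ for the indicator function of $A$. The letter $C$ denotes constants which may change from line to line.

\subsection{Boundary values of the resolvent}
Let $W=\la x\ra^{-d}$, and let $X_+=WL^2$ and $X_-=W^{-1}L^2$ be the associated dual pair of weighted spaces. For $V\in L^\infty$ with $\Im V\le0$, set $G(z)=(H_0+V-z)^{-1}$, $\Im z>0$. We use Naboko's theorem on maximally dissipative operators, in the form given in \cite[Lemma 3.1]{AENSS}. For Hilbert--Schmidt operators $J_1,J_2$, it says that $J_1G(\lambda+i\eta)J_2$ converges in Hilbert--Schmidt norm as $\eta\downarrow0$ for almost every $\lambda$, and that
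\begin{equation}\label{eq:naboko}
\big|\{\lambda\in\R:\|J_1G(\lambda+i\eta)J_2\|_\HS>T\}\big|\le C\,T^{-1}\|J_1\|_\HS\|J_2\|_\HS,\qquad \eta,T>0.
\end{equation}

\begin{lem}\label{lem:bv}
For almost every $\lambda$, $G(\lambda+i\eta)$ converges in norm, as $\eta\downarrow0$, to a compact operator $G(\lambda):X_+\to X_-$. If $I$ is a compact interval, $0<\eta\le1$ and $J$ is Hilbert--Schmidt, then
\[
\int_I\|WG(\lambda+i\eta)W\|^{1/2}\,d\lambda\le C,\qquad \int_I\|WG(\lambda+i\eta)J\|^{1/2}\,d\lambda\le C\|J\|_\HS^{1/2},
\]
where $C$ depends only on $d$, $I$ and a bound for $\|V\|_\infty$.
\end{lem}
\begin{proof}
Let $c=\|V\|_\infty+1$ and $\mathcal R=(H_0+V+c)^{-1}$. By the Neumann series, the kernel of $\mathcal R$ is dominated by that of $(H_0+1)^{-1}$. Hence $W\mathcal R$ is compact, and $W\mathcal R^d$ and $\mathcal R^dW$ have uniformly bounded Hilbert--Schmidt norms. Now insert
\[
G(z)=\sum_{j<m}(z+c)^j\mathcal R^{j+1}+(z+c)^m\mathcal R^mG(z)
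\]
with $m=2d$ or $m=d$, and apply Naboko's theorem to the last term.
\end{proof}

When $V$ is real, $G(\lambda)^*$ is the boundary value from below, and $\Im G(\lambda)=(G(\lambda)-G(\lambda)^*)/2i\ge0$. For $V=0$ we denote the two boundary values by $G_0^\pm$.

\subsection{Non-grazing waves and wave operators}\label{sec:wave}
Let $\T$ be the space of functions with $\hat\varphi\in C_0^\infty(\{\xi''\neq0\})$, and let $S=\{|x''|\le r_0\}$ be a layer. Integration by parts in $\xi''$ and then in $\xi'$ gives, for $\varphi\in\T$ and every $m$,
\begin{equation}\label{eq:decay}
|e^{-itH_0}\varphi(x)|\le C_m\la t\ra^{-m}\la x\ra^{-m},\qquad x\in S,\ t\in\R.
\end{equation}
For $\hat\varphi$ supported in a fixed ball, $C_m$ grows at most polynomially in $1/\min_{\supp\hat\varphi}|\xi''|$ and in finitely many derivatives of $\hat\varphi$. In particular, $G_0^\pm\varphi=i\int_0^{\pm\infty}e^{it(\lambda-H_0)}\varphi\,dt$ decays rapidly on $S$. So does the free wave
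\[
w_\varphi=\frac1{2\pi i}(G_0^+-G_0^-)\varphi,
\]
which for $\lambda>0$ is a superposition of plane waves with density proportional to $\hat\varphi$ on the sphere $|\xi|^2=\lambda$. We fix a countable set $\T_0\subset\T$, invariant under translations by $\Z^k\times\{0\}$, whose Fourier transforms are dense in $C_0^\infty(\{\xi''\ne0\})$.

Let $V$ be real, bounded and supported in $S$, and let $H=H_0+V$. By \eqref{eq:decay}, the wave operators $\Omega_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}$ exist, and
\begin{equation}\label{eq:cook}
\Omega_\pm\varphi=\varphi+i\int_0^{\pm\infty}e^{itH}Ve^{-itH_0}\varphi\,dt,\qquad\varphi\in\T.
\end{equation}
Let $P_{ac}$ be the projection onto the absolutely continuous subspace of $H$. Let $\F$ be a spectral representation of this subspace on $\int^\oplus\mathfrak m(\lambda)\,d\lambda$, extended by zero to the singular subspace. Since $1_I(H)W$ is Hilbert--Schmidt for bounded $I$, there are bounded operators $Z(\lambda):X_+\to\mathfrak m(\lambda)$ such that
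\begin{equation}\label{eq:Z}
(\F h)(\lambda)=Z(\lambda)h,\qquad \pi\|Z(\lambda)h\|^2=\Im\la h,G(\lambda)h\ra,\qquad h\in X_+,
\end{equation}
for almost every $\lambda$ \cite[Chapters 6 and 7]{Yafaev}. We often omit $\lambda$ from the notation. Put
\[
h_\varphi^\pm=\varphi+VG_0^\pm\varphi\in X_+,\qquad \Psi_\varphi=w_\varphi-GVw_\varphi\in X_-.
\]
Thus $\Psi_\varphi$ is the total field produced by the incident wave $w_\varphi$. Applying $\F$ to \eqref{eq:cook}, we get
\begin{equation}\label{eq:FOmega}
(\F\Omega_\pm\varphi)(\lambda)=Zh_\varphi^\pm,\qquad h_\varphi^+-h_\varphi^-=2\pi i\,Vw_\varphi .
\end{equation}
The resolvent identity gives $Gh_\varphi^+=G_0^+\varphi$ and $G^*h_\varphi^-=G_0^-\varphi$, and therefore
\begin{equation}\label{eq:Psi}
\Psi_\varphi=\pi^{-1}(\Im G)\,h_\varphi^- .
\end{equation}

\subsection{Four classical results}
We shall use the following facts.
\begin{enumerate}
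\item[(A)] \emph{Spectral averaging} \cite[Section 4]{CH}. If $H$ is self-adjoint, $b\ge0$ is bounded and $\mathcal N\subset\R$ is a Lebesgue null set, then $1_{\mathcal N}(H+sb^2)\,b=0$ for almost every $s\in\R$.
\item[(B)] \emph{Limiting absorption} \cite[Chapter XIV]{Hormander}. If $V$ is real, bounded and compactly supported, then $G(z):X_+\to X_-$ extends continuously to every $\lambda>0$.
\item[(C)] \emph{Rellich's lemma and unique continuation} \cite[Chapters XIV and XVII]{Hormander}. If $f\in L^2$ has compact support and $\hat f=0$ on the sphere $|\xi|^2=\lambda>0$, then $G_0^\pm f$ has compact support. A solution of $|\Delta\psi|\le C|\psi|$ in a connected open set which vanishes on an open subset vanishes identically.
\item[(D)] \emph{Keldysh's theorem} \cite[Chapter V, Theorem 8.1]{GK}. Let $N$ be an injective self-adjoint operator in some Schatten class. If $K$ is compact and $I+K$ is invertible, then the root vectors of $(I+K)N$ span a dense subspace.
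\end{enumerate}

\section{Source representation for a medium with a random defect}\label{sec:source}

\subsection{Formulation of the random defect problem}
Let $u\in L^\infty(\R^d)$ be non-negative, compactly supported and non-zero. For a bounded sequence $q=(q_n)_{n\in\Z^k}$, define
\[
u_n(x)=u(x'-n,x''),\qquad V_q=\sum_{n\in\Z^k}q_nu_n,\qquad H_q=H_0+V_q .
\]
We choose the layer $S$ to contain $\supp u$.

\begin{assump}\label{ass}
The couplings $q_n$ are real, bounded, independent and identically distributed, and their law is absolutely continuous.
\end{assump}

Let $U_n$ be the translation by $(n,0)$, and let $(\tau_nq)_j=q_{j-n}$. A measurable, uniformly bounded family of operators $X_q$ is called \emph{covariant} if $U_nX_qU_n^*=X_{\tau_nq}$. Bounded functions of $H_q$ and the wave operators are covariant. We want to show that $\Ran\Omega_\pm=\Ran1_{[0,\infty)}(H_q)$ almost surely.

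\subsection{Effective sources for one cell}
In the rest of this section $q$ is a fixed bounded real sequence, $V=V_q$ and $H=H_q$. Let $b=\sqrt u$ and $\h=L^2(\{u>0\})$. Changing $q_0$ to $q_0+s$ turns $H$ into $H+su$. A field of the modified medium can be written as $\Psi_\varphi+Gb\phi$, that is, as a field of the original medium plus the field of an effective source $b\phi$. The density $\phi\in\h$ has to solve
\begin{equation}\label{eq:source}
(I+sM)\phi=-s\,b\Psi_\varphi,\qquad M=M(\lambda):=bG(\lambda)b .
\end{equation}
The operator $M$ is compact on $\h$. The numbers $s\in\mathbb C$ for which $I+sM$ is not invertible are the \emph{characteristic values} of the cell. Expanding the solution of \eqref{eq:source} in powers of $s$ leads to the subspace
\[
\mathcal C=\overline{\operatorname{span}}\{M^jb\Psi_\varphi:\ j\ge0,\ \varphi\in\T_0\}\subset\h .
\]
We say that the cell is \emph{controllable at} $\lambda$ if $G(\lambda)$ exists and $\mathcal C=\h$.

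\begin{lem}\label{lem:real}
If the cell is controllable at $\lambda$, then it has no real characteristic value.
\end{lem}
\begin{proof}
Suppose that $(I+sM)\phi=0$ with $s$ real and $\phi\ne0$. Then $\Im\la b\phi,Gb\phi\ra=0$, so $(\Im G)b\phi=0$. Consequently $M^*\phi=M\phi=-\phi/s$, and $\la\phi,b\Psi_\varphi\ra=0$ by \eqref{eq:Psi}. Hence $\phi\perp\mathcal C$.
\end{proof}

\subsection{Characterization of the radiating sources}
The subspace $\Ran\Omega_+$ reduces $H$ and is generated by $\Omega_+\T_0$. By \eqref{eq:FOmega}, its fibre at $\lambda$ is the closed span of the vectors $Zh_\varphi^+$, $\varphi\in\T_0$. Let $\mathcal O=\mathcal O(\lambda)$ be the closure of $\operatorname{span}\{h_\varphi^+:\varphi\in\T_0\}$ in $X_+$ with respect to the seminorm $(\Im\la h,Gh\ra)^{1/2}$. In particular, $\mathcal O$ is a norm-closed subspace. It consists of the sources which emit only free waves. Indeed, by \eqref{eq:Z}, for $h\in X_+$,
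\begin{equation}\label{eq:O}
P_{ac}1_{(0,\infty)}(H)h\in\Ran\Omega_+\quad\Longleftrightarrow\quad h\in\mathcal O(\lambda)\ \text{ for almost every }\lambda>0 .
\end{equation}
In the same way, \eqref{eq:FOmega} shows that
\begin{equation}\label{eq:Vw}
\Ran\Omega_-\subset\Ran\Omega_+\quad\Longrightarrow\quad Vw_\varphi\in\mathcal O(\lambda)\ \text{ for all $\varphi\in\T_0$ and almost every }\lambda>0 .
\end{equation}

\subsection{Reduction to controllability}

\begin{prop}\label{prop:reduce}
Assume that the cell is controllable at almost every $\lambda>0$.
\begin{itemize}
\item[(i)] For almost every $s\in\R$, the spectral measures of $H+su$ associated with the vectors $b\phi$, $\phi\in\h$, are absolutely continuous on $[0,\infty)$.
\item[(ii)] Assume also that $\Ran\Omega_-\subset\Ran\Omega_+$ holds for $H$, and for $H+su$ for uncountably many real $s$. Then $P_{ac}1_{(0,\infty)}(H)b\phi\in\Ran\Omega_+$ for every $\phi\in\h$.
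\end{itemize}
\end{prop}
\begin{proof}
Objects associated with $H+su$ carry the superscript $s$. Let $\mathcal N$ be the null set consisting of $0$ and of those $\lambda>0$ at which the cell is not controllable. Let $\lambda>0$ lie outside $\mathcal N$, and let $s$ be real. By Lemma \ref{lem:real}, the operator
\[
T_s=(I+suG)^{-1}=I-sb(I+sM)^{-1}bG
\]
exists on $X_+$. Hence $G^s(\lambda)$ exists and equals $GT_s$. The singular parts on $[0,\infty)$ of the measures in (i) are therefore carried by $\mathcal N$, which does not depend on $s$. Now (i) follows from (A).

For (ii), we first show that $T_s\mathcal O^s=\mathcal O$. If $h=g+suGg$, then
\[
\Im\la h,G^sh\ra=\Im\la g+suGg,Gg\ra=\Im\la g,Gg\ra,
\]
so $T_s$ is a bijection which carries one seminorm to the other. Moreover $(I+suG)h_\varphi^+=h_\varphi^++suG_0^+\varphi=h_\varphi^{+,s}$. This proves the claim.

Choose a convergent sequence of distinct non-zero numbers $s_j$ for which the inclusion of ranges holds. By \eqref{eq:Vw}, for almost every $\lambda>0$ and every $s\in\{s_j\}$, the space $\mathcal O$ contains both $Vw_\varphi$ and $T_s(V+su)w_\varphi$. Since $T_s=I-sT_suG$ and $T_sb=b(I+sM)^{-1}$,
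\[
T_s(V+su)w_\varphi=Vw_\varphi+sT_su\Psi_\varphi=Vw_\varphi+s\,b(I+sM)^{-1}b\Psi_\varphi .
\]
Thus the meromorphic function $s\mapsto b(I+sM)^{-1}b\Psi_\varphi$, taken with values in $X_+/\mathcal O$, vanishes at every $s_j$. It then vanishes identically, and so do its Taylor coefficients at $0$. This means that $b\,\mathcal C\subset\mathcal O$. As $\mathcal C=\h$, we conclude by \eqref{eq:O}.
\end{proof}

\section{Absence of guided states in the defect}\label{sec:main}

We now verify that the hypotheses of Proposition \ref{prop:reduce} hold almost surely.

\subsection{Equality of the incoming and outgoing subspaces}
Let $\chi_0$ be the indicator function of the column $[0,1)^k\times\R^{d-k}$.

\begin{lem}\label{lem:sojourn}
For every $\varphi\in\T$ there is a constant $C_\varphi$ such that, for every covariant family $X$,
\[
\E\int_\R\|X_qe^{-itH_0}\varphi\|^2\,dt\le C_\varphi\,\E\|\chi_0X_q\|_\HS^2 .
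\]
\end{lem}
\begin{proof}
Integration by parts shows that $C_\varphi:=\sum_n\int|\la\varphi,U_ne^{-itH_0}\varphi\ra|\,dt$ is finite. Schur's test for the Gram kernel of the family $U_ne^{-itH_0}\varphi$ then gives
\[
\sum_n\int_\R|\la g,U_ne^{-itH_0}\varphi\ra|^2\,dt\le C_\varphi\|g\|^2,\qquad g\in L^2 .
\]
Decompose $\R^d$ into columns and use covariance and the stationarity of $q$. The left-hand side in the lemma becomes $\E\sum_n\int\|\chi_0X_qU_ne^{-itH_0}\varphi\|^2dt$. Apply the last inequality to $g=X_q^*\chi_0e_j$, where $(e_j)$ is an orthonormal basis, and sum over $j$.
\end{proof}

\begin{prop}\label{prop:ranges}
Almost surely, $\Ran\Omega_-=\Ran\Omega_+$.
\end{prop}
\begin{proof}
Complex conjugation exchanges the two ranges, so one inclusion suffices. Fix $\varphi\in\T_0$ and a real $f\in C_0^\infty(\R)$ with $f(H_0)\varphi=\varphi$. Let $Q=I-\Omega_+\Omega_+^*$, which commutes with $H=H_q$, and set
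\[
\psi=Q\Omega_-\varphi,\qquad \psi_\sigma=e^{-i\sigma H}\psi=Q\Omega_-e^{-i\sigma H_0}\varphi .
\]
Then $f(H)\psi=\psi$, and we must show that $\psi=0$. The operators $\chi_01_Sf(H)$ and $\chi_01_Sf(H_0)$ have uniformly bounded Hilbert--Schmidt norms, as in the proof of Lemma \ref{lem:bv}. We apply Lemma \ref{lem:sojourn} to $1_Sf(H)Q\Omega_-$ and to $1_Sf(H_0)e^{itH_0}Q\Omega_-$. This gives, uniformly in $t\in\R$,
\begin{equation}\label{eq:two}
\E\int_\R\|1_S\psi_\sigma\|^2d\sigma\le C,\qquad \E\int_\R\|1_Sf(H_0)e^{itH_0}\psi_\sigma\|^2d\sigma\le C .
\end{equation}
For $t\ge0$, define $\Phi(\sigma,t)=\la\psi_\sigma,f(H_0)e^{itH_0}\psi_{\sigma+t}\ra$. Then
\[
\partial_\sigma\Phi=i\la V\psi_\sigma,f(H_0)e^{itH_0}\psi_{\sigma+t}\ra-i\la f(H_0)e^{-itH_0}\psi_\sigma,V\psi_{\sigma+t}\ra .
\]
By \eqref{eq:two} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Phi}
\E\int_\sigma^\infty|\partial_\rho\Phi(\rho,t)|\,d\rho\le C\varepsilon(\sigma),\qquad\varepsilon(\sigma)^2:=\E\int_\sigma^\infty\|1_S\psi_\rho\|^2d\rho,
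\end{equation}
with $C$ independent of $t$.

By Duhamel's formula, $\|(e^{i\tau H_0}-e^{i\tau H})\psi_\sigma\|\le\|V\|_\infty\int_{|\rho-\sigma|\le|\tau|}\|1_S\psi_\rho\|\,d\rho$. Almost surely, this tends to $0$ as $\sigma\to\infty$, for every $\tau$. Fourier inversion gives $\|(g(H_0)-g(H))\psi_\sigma\|\to0$ for every $g\in C_0^\infty(\R)$. Taking $g(\lambda)=f(\lambda)e^{it\lambda}$, we find that $\Phi(\sigma,t)\to\|\psi\|^2$ as $\sigma\to\infty$. Hence \eqref{eq:Phi} yields
\[
\E\,\big|\,\|\psi\|^2-\Phi(\sigma,t)\big|\le C\varepsilon(\sigma).
\]
On the other hand, as $t\to\infty$,
\[
\Phi(\sigma,t)=\la e^{itH}e^{-itH_0}f(H_0)\psi_\sigma,\psi_\sigma\ra\longrightarrow\la\Omega_+f(H_0)\psi_\sigma,\psi_\sigma\ra=0 .
\]
Therefore $\E\|\psi\|^2\le C\varepsilon(\sigma)$, and $\varepsilon(\sigma)\to0$ as $\sigma\to\infty$.
\end{proof}

\subsection{Switching off the distant cells}\label{sec:off}
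Fix an open ball $D\supset\supp u$, and let $\Lambda_0$ be the finite set of $n$ for which $\supp u_n$ meets $\overline D$. Fix a bounded real sequence $q$, and put
\[
V_1=\sum_{n\in\Lambda_0}q_nu_n,\qquad H_1=H_0+V_1 .
\]
We denote by $G_1$, $M_1$ and $\Psi^1_\varphi$ the objects associated with $H_1$. By (B), they exist for all $\lambda>0$.

Let $\mathcal V$ be the affine Banach space of complex sequences $a$ such that $a_n=q_n$ on $\Lambda_0$ and $\sup_n\la n\ra^{2d}|a_n-q_n|<\infty$. For $a\in\mathcal V$, the multiplication operator $V_a-V_q$ is bounded from $X_-$ to $X_+$. Let $\lambda>0$ be such that $G=G(\lambda)$ exists for $H_q$. Let $\mathcal U\subset\mathcal V$ be the open set on which $I+(V_a-V_q)G$ is invertible on $X_+$. On $\mathcal U$ we define the holomorphic functions
\begin{equation}\label{eq:Ga}
G^a=G\big(I+(V_a-V_q)G\big)^{-1},\qquad M^a=bG^ab,\qquad\Psi_\varphi^a=w_\varphi-G^aV_aw_\varphi .
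\end{equation}
If $\Im a_n\le0$ for all $n$, the resolvent identity shows that $G^a$ is the boundary value of the resolvent of $H_0+V_a$.

For $\Re\zeta>0$ and for $\zeta=0$, define $a(\zeta)\in\mathcal V$ by
\[
a_n(\zeta)=\frac{q_n}{1+i\zeta\la n\ra^{-2d-1}q_n},\qquad n\notin\Lambda_0 .
\]
This is holomorphic for $\Re\zeta>0$ and continuous on $[0,\infty)$, with $a(0)=q$. On compact subsets of $\{\Re\zeta>0\}$ and of $[0,\infty)$,
\begin{equation}\label{eq:tail}
|a_n(\zeta)-q_n|\le C\la n\ra^{-2d-1}.
\end{equation}
For $n\notin\Lambda_0$ and $|\arg\zeta|\le\pi/4$, we also have
\begin{equation}\label{eq:small}
|a_n(\zeta)|\le\sqrt2\,\min\big(|q_n|,\ \la n\ra^{2d+1}/|\zeta|\big).
\end{equation}

The whole family lies in $\mathcal U$. To see this, note that for each $n$ either $a_n(\zeta)=q_n$ or $\Im a_n(\zeta)<0$. If $f=-(V_a-V_q)Gf$, then
\[
0\le\Im\la f,Gf\ra=\sum_n\Im a_n\int u_n|Gf|^2 .
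\]
It follows that $(V_a-V_q)Gf=0$, so $f=0$, and the Fredholm alternative applies.

\begin{lem}\label{lem:limit}
For almost every $\lambda>0$, as $\zeta\to+\infty$ along the real axis,
\[
\|1_D(G^{a(\zeta)}-G_1)1_D\|\to0,\qquad\|b(\Psi_\varphi^{a(\zeta)}-\Psi^1_\varphi)\|\to0\quad\text{for all }\varphi\in\T_0 .
\]
\end{lem}
\begin{proof}
Let $\chi$ be the indicator function of a ball containing $D$ and $\supp V_1$, and let $I\subset(0,\infty)$ be a compact interval. Take $|\arg\zeta|\le\pi/4$ with $|\zeta|\ge1$, and write $a=a(\zeta)$ and $\tilde V=V_a-V_1$. We first evaluate all resolvents at $z=\lambda+i\eta$, with $\lambda\in I$ and $0<\eta\le1$. We have $G_1\chi=G_0\chi F$, where $F=\chi-V_1G_1\chi$ is uniformly bounded by (B). Hence
\[
\chi(G^a-G_1)\chi=-\chi G^a\tilde VG_0\chi F .
\]
Choose $\gamma\in C_0^\infty(\R^d)$ equal to $1$ for $|\xi|^2\le\max I+1$, and $\gamma_0\in C_0^\infty(\R^{d-k})$ equal to $1$ near $0$. For $0<\delta\le1$, let $\Theta$ be the Fourier multiplier with symbol $\gamma(\xi)\gamma_0(\xi''/\delta)$. It selects the grazing directions, and $\|\Theta\chi\|_\HS\le C\delta^{1/2}$.

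For the grazing part, we use $G^a\tilde VG_0=G_0-G^a-G^aV_1G_0$ to obtain
\[
\|\chi G^a\tilde VG_0\Theta\chi\|\le C\|WG^a\Theta\chi\|+C\big(1+\|WG^aW\|\big)\|WG_0\Theta\chi\| .
\]
By Lemma \ref{lem:bv} and the Cauchy--Schwarz inequality, the fourth root of this expression has integral at most $C\delta^{1/8}$ over $I$.

The symbol of $I-\Theta$ is $(1-\gamma)+\gamma(1-\gamma_0(\xi''/\delta))$. The multiplier $(1-\gamma)/(|\xi|^2-z)$ has bounded derivatives of all orders, so it preserves polynomially weighted $L^2$ spaces. The second term is covered by \eqref{eq:decay} and the formula $G_0(z)=i\int_0^\infty e^{it(z-H_0)}dt$. Thus, for some $m$,
\[
\|\la x\ra^{3d+1}1_SG_0(I-\Theta)\chi\|\le C\delta^{-m}.
\]
By \eqref{eq:small}, it follows that $\|\chi G^a\tilde VG_0(I-\Theta)\chi\|\le C|\zeta|^{-1}\delta^{-m}\|WG^aW\|$.

Choose $\delta=|\zeta|^{-1/(2m)}$ and let $\eta\downarrow0$, using Fatou's lemma. We find $\epsilon>0$ such that
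\[
\int_I\Delta(\zeta,\lambda)\,d\lambda\le C|\zeta|^{-\epsilon},\qquad
\Delta:=\|\chi(G^{a(\zeta)}-G_1)\chi\|^{1/4}+\|\zeta^{-1}WG^{a(\zeta)}W\|^{1/4}.
\]
For almost every $\lambda$, the function $\Delta$ is subharmonic in $\Re\zeta>0$. Its supremum over $[2^l,2^{l+1}]$ is therefore at most a constant times its mean over $\{2^{l-1}\le|\zeta|\le2^{l+2},\ |\arg\zeta|\le\pi/4\}$. So the sum over $l\ge1$ of these suprema is integrable on $I$. Consequently, $\Delta(\zeta,\lambda)\to0$ as $\zeta\to+\infty$, for almost every $\lambda\in I$. This proves the first limit. The second follows from
\[
\Psi^a_\varphi-\Psi^1_\varphi=-(G^a-G_1)V_1w_\varphi-G^a\tilde Vw_\varphi,\qquad\|\tilde Vw_\varphi\|_{X_+}\le C/|\zeta| .\qedhere
\]
\end{proof}

\subsection{Characteristic values of the cell}
The cell has infinitely many characteristic values, and we must prevent them from escaping to infinity as $\zeta$ varies. For this purpose we isolate a principal part of $M^a$ which does not depend on $a$.

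\begin{lem}\label{lem:factor}
Let $\lambda>0$. There are a Hilbert space $\X$, an injective operator $L:\h\to\X$ with dense range, a Hilbert--Schmidt operator $B:\X\to\X\oplus L^2(D)$ and a self-adjoint contraction $J$ on $\X$, all depending only on $\lambda$ and $V_1$, with the following properties.
\begin{itemize}
\item[(i)] The eigenvalues of the compact operator $N=LL^*$ satisfy $0<\nu_j\le Cj^{-2/d}$.
\item[(ii)] For $a\in\mathcal U$,
\[
M^a=L^*(I+K^a)L,\qquad K^a=B^*(J\oplus1_DG^a1_D)B .
\]
The same formulas hold for $M_1$, with $G_1$ and $K_1$ in place of $G^a$ and $K^a$.
\item[(iii)] $I+K_1$ is invertible for all $\lambda>0$ outside a discrete set.
\end{itemize}
\end{lem}
\begin{proof}
Let $A$ be the Dirichlet realization of $H_1-\lambda$ in $D$. The operator $\Pi=(1-A)_+$ has finite rank, and $A+\Pi\ge1$. Put $Y=(A+\Pi)^{-1/2}$, $L=Yb$ and $\X=\overline{\Ran L}\subset L^2(D)$. Then (i) follows from Weyl's law for $A$.

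Choose a real $\theta\in C_0^\infty(D)$ equal to $1$ near $\supp u$, and define
\[
B_0y=[H_0,\theta]Yy-\theta\Pi Yy,\qquad y\in\X .
\]
On the subspace of finite codimension where $\Pi Yy=0$, the function $Yy$ solves $(H_1-\lambda)Yy=0$ in $D\setminus\supp u$. By interior regularity, $Yy$ and $\nabla Yy$ are then bounded by $C\|y\|$ on $\supp\nabla\theta$. An operator which is bounded into $L^\infty$ of a bounded set is Hilbert--Schmidt into $L^2$ of that set. Hence $B_0$ and $1_{\supp\nabla\theta}Y|_\X$ are Hilbert--Schmidt, and the operator $K_0$ on $\X$ defined by $\la\tilde y,K_0y\ra=-\la\theta Y\tilde y,B_0y\ra$ is of trace class.

For $y=L\phi$, we have
\begin{equation}\label{eq:cutoff}
(H_1-\lambda)\theta Yy=b\phi+B_0y .
\end{equation}
With $\tilde y=L\tilde\phi$, this gives $\la\tilde y,K_0y\ra=\la\tilde y,y\ra-\la\theta Y\tilde y,(H_1-\lambda)\theta Yy\ra$, so $K_0$ is self-adjoint.

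Let $\mathcal G$ be $G^a$ or $G_1$. Since $V_a=V_q=V_1$ in $D$, formula \eqref{eq:Ga} shows that both $\mathcal G$ and $\mathcal G^*$ map $(H_1-\lambda)v$ to $v$, for every $v\in H^2$ supported in $D$. By \eqref{eq:cutoff},
\begin{equation}\label{eq:Gb}
\mathcal Gb\phi=\theta Yy-\mathcal GB_0y,\qquad\mathcal G^*b\tilde\phi=\theta Y\tilde y-\mathcal G^*B_0\tilde y .
\end{equation}
Using these identities in turn, we obtain
\[
\la b\tilde\phi,\mathcal Gb\phi\ra=\la\tilde y,y\ra+\la\tilde y,K_0y\ra+\la B_0\tilde y,\mathcal GB_0y\ra .
\]
This is (ii), with $By=(|K_0|^{1/2}y,B_0y)$ and $J=\operatorname{sgn}K_0$.

For (iii), suppose that $(I+K_1)y=0$. Choose $\phi_j$ with $L\phi_j\to y$, and put $\psi=\theta Yy-G_1B_0y$. By \eqref{eq:Gb}, $G_1b\phi_j\to\psi$ in $H^1_{\mathrm{loc}}$. Hence $b\psi=L^*(I+K_1)y=0$.

Write $G_1B_0y=G_0^+f$, where $f=B_0y-V_1G_1B_0y$ has compact support. Then
\[
0=\Im\la y,(I+K_1)y\ra=\Im\la B_0y,G_1B_0y\ra=\Im\la f,G_0^+f\ra,
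\]
so $\hat f$ vanishes on the sphere $|\xi|^2=\lambda$. By (C), $G_1B_0y$ vanishes outside any ball containing $\supp\theta$. Thus $\psi$ belongs to $\mathcal Q=\{v\in H_0^1(D):bv=0\}$.

Moreover, $(H_1-\lambda)\psi=\lim b\phi_j$ in $H^{-1}(D)$, and this functional annihilates $\mathcal Q$. The quadratic form of $H_1$ restricted to $\mathcal Q$ has discrete spectrum. If $\lambda$ lies outside this spectrum, then $\psi=0$. In that case $b\phi_j\to0$ in $H^{-1}(D)$, and $y=\lim Yb\phi_j=0$.
\end{proof}

\begin{lem}\label{lem:circles}
Fix $\lambda$, $V_1$ and $\beta<\infty$. There are arbitrarily large $R$ with the following property. If $\|1_DG^a1_D\|\le\beta$ and $\|(I+K^a)^{-1}\|\le\beta$, then $I+sM^a$ is invertible for all $|s|=R$. The same holds for $M_1$, under the corresponding bounds.
\end{lem}
\begin{proof}
Write $K=K^a=B^*XB$, where $\|X\|\le1+\beta$. The operator $I+sM^a$ is invertible if and only if $I+s(I+K)N$ is. Whenever $I+sN$ is invertible,
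\[
I+s(I+K)N=(I+K)\big[I-B^*X'B(I+sN)^{-1}\big](I+sN),\qquad X'=X-XB(I+K)^{-1}B^*X .
\]
The norm of $X'$ is bounded in terms of $\beta$ and $\|B\|$. The bracket is invertible as soon as $\|X'\|\,\|B(I+sN)^{-1}B^*\|<1$. If $(e_j)$ is an orthonormal eigenbasis of $N$, then
\[
\sup_{|s|=R}\|B(I+sN)^{-1}B^*\|\le\sum_j\frac{\|Be_j\|^2}{|1-R\nu_j|}.
\]
By Lemma \ref{lem:app}, the right-hand side tends to zero along a sequence $R\to\infty$.
\end{proof}

\subsection{Controllability and completeness}

\begin{prop}\label{prop:control}
Almost surely, the cell is controllable at almost every $\lambda>0$.
\end{prop}
\begin{proof}
By Fubini's theorem, it suffices to fix $\lambda>0$ such that, for almost every $q$, the operator $G(\lambda)$ exists, the conclusions of Lemma \ref{lem:limit} hold and $I+K_1$ is invertible. We then have to prove controllability at $\lambda$ for almost every $q$.

We shall use the following observation twice. Let $\mathcal E$ be an event. Suppose that for almost every $q$ there are a finite set $\Lambda\subset\Z^k\setminus\Lambda_0$ and a neighbourhood of $q_\Lambda$ in $\R^\Lambda$ in which the set $\{a_\Lambda:(a_\Lambda,q_{\Lambda^c})\in\mathcal E\}$ is Lebesgue null. Then $\mathcal E$ has probability zero. This follows from Fubini's theorem and Assumption \ref{ass}, since there are only countably many sets $\Lambda$ and rational boxes.

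Let $a^\Lambda(\zeta)$ be equal to $a(\zeta)$ on $\Lambda$ and to $q$ elsewhere. By \eqref{eq:tail}, $a^\Lambda(\zeta)\to a(\zeta)$ in $\mathcal V$ as $\Lambda$ increases, uniformly on the compact paths used below. We identify the sequences which equal $q$ outside $\Lambda$ with $\mathbb C^\Lambda$.

\smallskip
\emph{Step 1: $I+K^q$ is almost surely invertible.} By Lemma \ref{lem:limit}, $K^{a(\zeta)}\to K_1$ in trace norm. Hence $\det(I+K^{a(\zeta_1)})\ne0$ for some $\zeta_1>0$. For large $\Lambda$, the path $a^\Lambda([0,\zeta_1])$ lies in $\mathcal U$ and joins $q$ to a point where this determinant is non-zero. The determinant is thus a non-zero holomorphic function on the component of $\mathcal U\cap\mathbb C^\Lambda$ which contains $q$. Its real zeros form a null set, and the observation applies.

\smallskip
\emph{Step 2: the limiting medium.} We claim that no eigenvector $\phi$ of $M_1^*$ with eigenvalue $\nu\ne0$ is orthogonal to all $b\Psi^1_\varphi$. Suppose otherwise, and put $\psi=G_1^*b\phi$ and $f=b\phi-V_1\psi$. Then $f$ has compact support, $\psi=G_0^-f$, and
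\[
\la f,w_\varphi\ra=\la\phi,b\Psi^1_\varphi\ra=0,\qquad\varphi\in\T_0 .
\]
So $\hat f$ vanishes on the sphere $|\xi|^2=\lambda$, and $\psi$ has compact support by (C). Since $b\psi=\nu\phi$, we have $(H_1-\lambda)\psi=\nu^{-1}u\psi$. Unique continuation gives $\psi=0$, and hence $\phi=0$.

\smallskip
\emph{Step 3: transport of finitely many characteristic values.} Fix $R_0>0$, and let $q$ be such that $I+K^q$ is invertible. The function $\det(I+K^{a(\zeta)})$ is non-zero for small and for large real $\zeta\ge0$, and its zeros in $\Re\zeta>0$ are isolated. Let $\Gamma$ be the half-line $[0,\infty)$, with finitely many small detours around these zeros. Along $\Gamma$, and at its endpoint $H_1$, the two norms in Lemma \ref{lem:circles} are bounded by some $\beta$. Choose $R\ge R_0$ from that lemma.

Let $P^a$ be the Riesz projection of $M^a$ for the eigenvalues of modulus greater than $1/R$, and define $P_1$ in the same way for $M_1$. The projection $P^{a(\zeta)}$ is continuous along $\Gamma$ and converges in norm to $P_1$. It therefore has a constant finite rank $r$.

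The vectors $P_1M_1^jb\Psi^1_\varphi$ span $\Ran P_1$. Otherwise, their annihilator in $\Ran P_1^*$ would be a non-zero finite-dimensional subspace invariant under $M_1^*$, and it would contain an eigenvector excluded by Step 2. We may thus choose $j_i\ge0$, $\varphi_i\in\T_0$ and $g_l\in\h$ such that
\[
\mathcal D(a)=\det\Big(\la g_l,P^a(M^a)^{j_i}b\Psi^a_{\varphi_i}\ra\Big)_{i,l=1}^r
\]
has a non-zero limit along $\Gamma$. Here $\mathcal D=1$ if $r=0$. Choose $\zeta_1\in\Gamma$ with $\mathcal D(a(\zeta_1))\ne0$.

For large $\Lambda$, consider the image under $a^\Lambda$ of the part of $\Gamma$ between $0$ and $\zeta_1$. It has a connected neighbourhood in $\mathcal U\cap\mathbb C^\Lambda$ on which $I+sM^a$ is invertible for $|s|=R$. On this neighbourhood, $P^a$ has rank $r$, and $\mathcal D$ is holomorphic and not identically zero. Hence $\mathcal D(a)\ne0$ for almost every real $a_\Lambda$ near $q_\Lambda$.

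A closed invariant subspace of a compact operator is invariant under its Riesz projections. So, for these $a$, the subspace $\mathcal C$ associated with $H_a$ contains $\Ran P^a$. By the observation, almost surely $\mathcal C$ contains all root vectors of $M$ whose eigenvalue has modulus greater than $1/R_0$.

\smallskip
\emph{Step 4: conclusion.} Let $R_0\to\infty$ through the integers. By Step 1 and (D), the root vectors of the injective operator $(I+K^q)N$ are complete in $\X$. We have $ML^*=L^*(I+K^q)N$, and $L^*$ has dense range. Therefore the root vectors of $M$ with non-zero eigenvalues are complete in $\h$, and $\mathcal C=\h$.
\end{proof}

We can now state and prove our main result.

\begin{thm}\label{thm:main}
Let $1\le k<d$, let $u\in L^\infty(\R^d)$ be non-negative, compactly supported and non-zero, and let $q$ satisfy Assumption \ref{ass}. Then, almost surely,
\begin{equation}\label{eq:main}
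\Ran\Omega_+=\Ran\Omega_-=\Ran1_{[0,\infty)}(H_q).
\end{equation}
In particular:
\begin{itemize}
\item[(i)] the part of $H_q$ in $[0,\infty)$ is unitarily equivalent to $-\Delta$, and so has purely absolutely continuous spectrum;
\item[(ii)] for every $\psi$ in the subspace \eqref{eq:main} and every $r>0$, $\|1_{\{|x''|\le r\}}e^{-itH_q}\psi\|\to0$ as $t\to\pm\infty$;
\item[(iii)] for $\psi$ in a dense subset of that subspace, $\int_\R\|1_{\{|x''|\le r\}}e^{-itH_q}\psi\|^2dt<\infty$ for every $r>0$.
\end{itemize}
\end{thm}
\begin{proof}
Condition on $(q_n)_{n\ne0}$. By Propositions \ref{prop:ranges} and \ref{prop:control}, almost surely there is a set of values of $q_0$, of full probability, for which the two ranges coincide and the cell is controllable at almost every $\lambda>0$. This set has positive Lebesgue measure, so both parts of Proposition \ref{prop:reduce} apply at each of its points. Since the law of $q_0$ is absolutely continuous, we conclude that almost surely the projection
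\[
P=1_{[0,\infty)}(H_q)-\Omega_+\Omega_+^*
\]
annihilates $b\h$. By stationarity, almost surely $u_nP=0$ for all $n$.

The range of $P$ is invariant under $e^{-itH_q}$. Hence every $\psi\in\Ran P$ satisfies $V_qe^{-itH_q}\psi=0$ for all $t$, so that $e^{-itH_q}\psi=e^{-itH_0}\psi$ and $\Omega_+\psi=\psi$. As $\psi\perp\Ran\Omega_+$, we get $\psi=0$. This proves \eqref{eq:main}.

Statement (i) follows from the intertwining property, and (ii) from \eqref{eq:decay} and the density of $\T$. For (iii), take $\psi=\Omega_-\varphi$ with $\varphi\in\T_0$. Apply Lemma \ref{lem:sojourn} to $1_{\{|x''|\le r\}}f(H_q)\Omega_-$, for integer $r$ and with $f$ as in the proof of Proposition \ref{prop:ranges}.
\end{proof}

\section{Illustrations}\label{sec:ill}

\subsection{A weakly disordered fibre}
Let $d=3$ and $k=1$, and let $u$ be the indicator function of $[0,1)\times\Sigma$, where $\Sigma\subset\R^2$ is a disk. Take $q_n=-1+\epsilon\omega_n$, with $\omega_n$ independent and uniformly distributed on $[-1,1]$. For $\epsilon=0$ the variables separate. The transverse operator $-\Delta_{x''}-1_\Sigma$ has an eigenvalue $-\mu<0$, which gives a guided band $[-\mu,\infty)$ orthogonal to $\Ran\Omega_\pm$. Completeness therefore fails at all positive energies. By Theorem \ref{thm:main}, it holds almost surely for every $\epsilon>0$. Thus the positive part of the guided band disappears under arbitrarily weak disorder, and it is not replaced by localized states.

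\subsection{The lattice model}
Let $H_0$ now be the adjacency operator on $\Z^k\times\Z^{d-k}$, or on the half-lattice $\Z^{d-1}\times\{1,2,\dots\}$, in which case $k=d-1$. In both cases $\sigma(H_0)=[-2d,2d]$. Let $x_n=(n,0)$ in the first case and $x_n=(n,1)$ in the second, and put $H_q=H_0+\sum_{n\in\Z^k}q_n1_{\{x_n\}}$.

\begin{thm}\label{thm:lattice}
Under Assumption \ref{ass}, almost surely $\Ran\Omega_+=\Ran\Omega_-=\Ran1_{[-2d,2d]}(H_q)$. Statements (ii) and (iii) of Theorem \ref{thm:main} hold for this subspace.
\end{thm}
\begin{proof}
On the half-lattice we identify $H_0$ with the restriction of the operator on $\Z^d$ to functions which are odd in $x''$. Let $\T$ consist of the functions whose Fourier transform is smooth and supported where $\nabla_{\xi''}\sum_j2\cos\xi_j\ne0$. This space is dense, and \eqref{eq:decay} holds for it. Lemma \ref{lem:bv} holds because $W$ is now Hilbert--Schmidt.

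Replace $(0,\infty)$ by $(-2d,2d)$, and the threshold $0$ by $\pm2d$. The identities of Section \ref{sec:wave}, and the proofs of Propositions \ref{prop:reduce} and \ref{prop:ranges} and of Theorem \ref{thm:main}, then apply unchanged. Only Proposition \ref{prop:control} needs a new proof. Here $\h=\mathbb C$, so controllability means that $\Psi_\varphi(x_0)\ne0$ for some $\varphi\in\T_0$.

Fix $\lambda\in(-2d,2d)$ such that $G_0^\pm$ exist and $G(\lambda)$ exists almost surely. Let $\mathcal E_\lambda$ be the event that $\Psi_\varphi(x_0)=0$ for all $\varphi\in\T_0$. By \eqref{eq:Ga}, $\Psi_\varphi(x_0)$ is a rational function of any finite set of couplings. It therefore vanishes either identically in these couplings or on a null set. Thus, up to a null set, $\mathcal E_\lambda$ does not depend on any finite set of couplings, and its probability is $0$ or $1$.

Suppose that this probability is $1$ for all $\lambda$ in a set $A$ of positive measure. By stationarity and Fubini's theorem, there is a sequence $q$ such that $\Psi_\varphi(x_n)=0$ for all $n$, all $\varphi\in\T_0$ and almost every $\lambda\in A$. By \eqref{eq:Z}, \eqref{eq:FOmega} and \eqref{eq:Psi}, the vector $\psi=\Omega_-1_A(H_0)\varphi$ satisfies
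\[
(e^{-itH_q}\psi)(x_n)=\int_Ae^{-it\lambda}\Psi_\varphi(x_n)\,d\lambda=0\qquad\text{for all $n$ and $t$.}
\]
Hence $\psi$ evolves freely, and $\Omega_-\psi=\psi$. Since $\Omega_-$ is isometric, $\psi=1_A(H_0)\varphi$. Evaluating at $x_0$ and varying $\varphi$, we get $1_A(H_0)\delta_{x_0}=0$. But the spectral measure of $\delta_{x_0}$ for $H_0$ is a convolution of $d$ measures with positive densities on $(-2,2)$. It has a positive density on $(-2d,2d)$, which is a contradiction.
\end{proof}

\begin{rmk}
On the half-lattice, the absolute continuity contained in Theorem \ref{thm:lattice} is due to \cite{JL1}, and the use of zero-one arguments for rank-one random perturbations is familiar from \cite{JL3}. What is new is the absence of surface states in every dimension and at every disorder strength.
\end{rmk}

\section{Concluding remarks}\label{sec:concl}
We have shown that a random line or surface defect in a homogeneous medium neither guides nor traps waves at the energies of that medium. The effective source description reduces this global statement to the controllability of one cell. The proof is qualitative, and it gives no estimate of the time needed to leave the defect.

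Several cases are not covered. We used the density of the couplings both in spectral averaging and to discard analytic sets, so Bernoulli disorder requires another argument. We also assumed that the couplings are bounded and that $u$ has a fixed sign. If the background is a crystal, Rellich's lemma in Step 2 of the proof of Proposition \ref{prop:control} must be replaced by a statement about its Fermi surface. Finally, it would be of interest to treat bubbles of random radii, where the effective sources of \cite{AHY} depend non-linearly on the random parameter.

\appendix
\section{An estimate on circles}\label{app:circles}

\begin{lem}\label{lem:app}
Let $0<\nu_j\le Cj^{-2/d}$ and $\alpha_j\ge0$, with $\sum_j\alpha_j<\infty$. Then
\[
\liminf_{R\to\infty}\sum_j\frac{\alpha_j}{|1-R\nu_j|}=0 .
\]
\end{lem}
\begin{proof}
Put $\mu_j=1/\nu_j$, so that the terms are $\alpha_j\mu_j/|\mu_j-R|$. Let $\rho=2^l$ with $l\ge1$, and let $R\in[\rho,2\rho]$. The terms with $\mu_j\notin[\rho/2,4\rho]$ contribute at most $2\sum_j\alpha_j\min(1,\mu_j/\rho)$, which tends to zero as $l\to\infty$.

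The number $n$ of remaining terms is at most $C\rho^{d/2}$. Let $m_l$ be the sum of their weights $\alpha_j$. If $n\ge1$, remove from $[\rho,2\rho]$ the points within distance $\rho/(4n)$ of one of these $\mu_j$. The set that is left has measure at least $\rho/2$, and the mean of each $\mu_j/|\mu_j-R|$ over it is at most $C\log(2+n)\le Cl$. So, for some $R\in[\rho,2\rho]$, the remaining terms contribute at most $Clm_l$. Since $\sum_lm_l<\infty$, we have $\liminf_{l\to\infty}lm_l=0$.
\end{proof}

\end{document}
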